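\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\p}{\partial}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\BB}{{\cal B}}
\newcommand{\DD}{{\cal D}}
\newcommand{\KK}{{\cal K}}
\newcommand{\LL}{{\cal L}}
\newcommand{\OO}{{\cal O}}
\newcommand{\TT}{{\cal T}}
\newcommand{\XX}{{\cal X}}
\newcommand{\dd}{\,{\textup d}}
\newcommand{\de}{\delta}
\newcommand{\La}{\Lambda}
\newcommand{\supp}{\mathop{\rm supp}\nolimits}
\newcommand{\lspan}{\mathop{\rm span}\nolimits}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Global exact controllability of the Vlasov--Poisson system from an arbitrary open set}
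\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\textbf{Abstract.} We consider the Vlasov--Poisson system on a torus of dimension $d\ge2$, with a source term supported in an arbitrary non-empty open set. We prove that any two $C^1$ distributions with polynomial decay in velocity and equal masses can be joined exactly, in any positive time. No smallness assumption and no geometric condition are needed. The field that drives the particles to the control region is created by two fixed charge profiles.}

\tableofcontents

\section{Introduction}

A collisionless gas of particles interacting through the Coulomb or the Newton force obeys the Vlasov--Poisson system
\begin{align}
\p_tf+v\cdot\nabla_xf+E\cdot\nabla_vf&=G,\label{VP1}\\
E=\KK\rho_f+\tilde E,\qquad \rho_f&=\int_{\R^d}f\dd v,\label{VP2}\\
f(0)&=f_0.\label{VP3}
\end{align}
Here $f(t,x,v)$ is the distribution of the particles, $x\in\T^d=\R^d/\Z^d$, $v\in\R^d$, $d\ge2$, $\tilde E(t,x)$ is a given external field, and $G$ is a source. The operator $\KK$ is defined by
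$$
\KK\rho=\sigma\nabla\phi,\qquad \Delta\phi=\rho-\int_{\T^d}\rho\dd x,
$$
where $\sigma=1$ for a plasma and $\sigma=-1$ for a gravitating gas. For the global solvability of the unforced problem on $\T^3$, see \cite{BR}. We shall not use any result of this kind, and the dimension is arbitrary.

We regard $G$ as a control, which may act only in a given open set $\omega\subset\T^d$. Let us fix $\gamma>d$ and denote by $\XX$ the space of functions $f\in C^1(\T^d\times\R^d)$ such that
$$
\|f\|:=\sup_{x,v}\,(1+|v|)^\gamma\big(|f|+|\nabla_{x,v}f|\big)<\infty .
$$
Writing $J_T=[0,T]$, we can state our result as follows.

\begin{maintheorem}
Let $\omega\subset\T^d$ be a non-empty open set, let $T>0$, and let $\tilde E\in C(J_T,C^2(\T^d))$. For any $f_0,f_1\in\XX$ with
\begin{equation}\label{mass}
\iint f_0\dd x\dd v=\iint f_1\dd x\dd v
\end{equation}
there is a continuous control $G$ supported in $J_T\times\omega\times\R^d$ such that problem \eqref{VP1}--\eqref{VP3} has a unique regular solution on $J_T$, and
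$$
f(T)=f_1 .
$$
The total mass of $f(t)$ is independent of $t$. If $f_0,f_1\ge0$, then $f\ge0$ for $x\notin\omega$.
\end{maintheorem}

A more precise statement is given in Subsection \ref{S3.1}. Condition \eqref{mass} is forced by the requirement that the mass be conserved, which expresses the global neutrality of the plasma.

This control problem was introduced by Glass \cite{G03}, who proved two theorems. The first gives exact controllability from an arbitrary open set, for $d=2$ and small data. The second gives exact controllability for large data in any dimension, provided that $\omega$ contains the image of a hyperplane of $\R^d$. His approach is the return method, which Coron \cite{C96} and Glass \cite{G00} had applied to the incompressible Euler equations. Glass and Han-Kwan extended these theorems to systems with external forces \cite{GH12}, and obtained local results for the two-dimensional relativistic Vlasov--Maxwell system \cite{GH15}. Moyano \cite{M17} proved a local result for the two-dimensional Vlasov--Stokes system. Kazandjian, Pozzoli and Sigalotti \cite{KPS} studied approximate controllability of linear Liouville equations by potentials acting on the whole space. To the best of our knowledge, two questions about an arbitrary control region have remained open since \cite{G03}: controllability for large data in any dimension $d\ge2$, and controllability in dimension $d\ge3$, even for small data. The Main theorem answers both.

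As in \cite{G03}, we place charges in $\omega$, use their field to bring every particle to $\omega$, and absorb it there. There are two obstacles. First, the velocities are unbounded, and a given field hardly changes the direction of a very fast particle. For $d=2$, the lines that avoid $\omega$ have only finitely many directions, but for $d\ge3$ they may have a continuum of them. Second, large data cannot be made small by a change of the time scale, because the natural scaling $f\mapsto\de^{2-d}f(\de t,x,v/\de)$ does not decrease the supremum of $f$ as $\de\to0$. A strong field may focus the particles, and their own field then becomes large.

Our approach resembles the method of Nersisyan \cite{N11} for the compressible Euler system, which develops that of Agrachev and Sarychev \cite{AS05} and Shirikyan \cite{S06}. In \cite{N11}, a finite-dimensional force acts only on the velocity, while the density has to be controlled too. The idea is to pass to an extended system in which a new control $\xi$ transports the density directly, and to recover $\xi$ from a large force. The two systems are compared by means of a perturbative result and of the fact that rapid oscillations of $\xi$ do not affect the density. In our problem, we replace Newton's equation $\ddot X=E(t,X)$ by
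\begin{equation}\label{ext}
\dot z=\xi(t,z),
\end{equation}
where $\xi$ is the field of charges located in $\omega$. We carry this out in three steps.
\begin{enumerate}
\item[(i)] The quadratic term $(\xi\cdot\nabla)\xi$ is in general not an admissible force, and we do not try to generate it. Instead, we imitate \eqref{ext} by a finite sequence of pulses, each much shorter and stronger than the previous one, so that the velocity acquired earlier is negligible. A single pulse moves the particles by a map close to the identity. It therefore does not focus them, and the self-consistent field is bounded independently of the strength of the pulse.
\item[(ii)] Along a fast trajectory, $\xi$ oscillates rapidly, and only its average over a subtorus of $\T^d$ has an effect. We thus obtain one extended system for each subtorus. This family is compact, and a single control with values in a two-dimensional space steers all its members to the control region.
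\item[(iii)] For a given particle, the relevant subtorus can only shrink as the pulses get shorter, so it changes at most $d$ times. Hence it is enough to repeat the sequence of pulses $d+1$ times.
\end{enumerate}
In (ii) we use Coron's device of following each control by its reverse \cite{C96}. The classification of fast motions by lattices of resonances is classical in averaging theory; it was applied to observability on tori by Anantharaman and Maci\`a \cite{AM14}.

\medskip
\textbf{Notation.} The parameters $d,\sigma,\gamma$ and the set $\omega$ are fixed throughout. We also fix
\begin{itemize}
\item an open ball $B$ with $\overline B\subset\omega$, and $\chi\in C_0^\infty(\omega)$ such that $0\le\chi\le1$ and $\chi=1$ on $\overline B$;
\item non-negative functions $q_0\in C_0^\infty(\omega)$ and $Z\in C_0^\infty(\R^d)$ with unit integrals, $Z$ being even;
\item a non-negative function $b\in C_0^\infty(0,1)$ with $\int_0^1(1-s)b(s)\dd s=1$.
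\end{itemize}
Constants denoted by $C$ may depend on these objects. Matrices carry the operator norm. For a vector field $a$ on $\T^d$, we set
$$
|a|_{3/2}=\sup|a|+\sup|\nabla a|+\sup_{x\ne y}\frac{|\nabla a(x)-\nabla a(y)|}{|x-y|^{1/2}} .
$$
A smooth vector field $\xi$ on $\T^d$ is called \emph{small} if $|\xi|_{3/2}\max b\le1/8$. We write $e_k(x)=e^{2\pi ik\cdot x}$ for $k\in\Z^d$. Curves in $\T^d$ are identified with their lifts to $\R^d$ when convenient.

\section{Preliminaries on the Vlasov--Poisson system}

\subsection{Regular solutions}

The operator $\KK$ is the convolution with an integrable kernel. It is bounded from $H^{-1}$ to $L^2$ and, by the Schauder estimate, from $C^{1/2}$ to $C^{3/2}$.

A solution of \eqref{VP1}, \eqref{VP2} on $J_T$ is called \emph{regular} if $f\in C^1(J_T\times\T^d\times\R^d)$ and $\sup_t\|f(t)\|<\infty$. In this case $\rho_f$ and $E$ belong to $C(J_T,C^1(\T^d))$.

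\begin{lemma}\label{L.uniq}
Problem \eqref{VP1}--\eqref{VP3} has at most one regular solution.
\end{lemma}

\begin{proof}
Let $f,f'$ be two regular solutions, and let $E$ be the field of $f$. Then $w=f-f'$ satisfies
$$
\p_tw+v\cdot\nabla_xw+E\cdot\nabla_vw=-\KK\rho_w\cdot\nabla_vf',\qquad w(0)=0 .
$$
Set $n(t)=\sup_{x,v}(1+|v|)^\gamma|w(t)|$. Since $\gamma>d$, we have $|\KK\rho_w(t)|\le Cn(t)$. Along a characteristic, the velocity changes by at most $T\sup|E|$. Integration along the characteristics gives $n(t)\le C'\int_0^tn(s)\dd s$, where $C'$ depends on the two solutions. Hence $n=0$.
\end{proof}

The system is reversible. If $f$ is a regular solution corresponding to $(\tilde E,G)$, then $f(T-t,x,-v)$ is a regular solution corresponding to
\begin{equation}\label{rev}
\big(\tilde E(T-t,x),\,-G(T-t,x,-v)\big).
\end{equation}

\subsection{A perturbative result for one pulse}

Let $\Theta:\R\to[0,1]$ be a smooth function with bounded derivative and $\Theta(0)=1$. Given $\de>0$, a small field $\xi$, a function $g_0\in\XX$ and a number $M\in\R$, we look for a pair $(g,F)$ defined for $t\in J_\de$ and satisfying
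\begin{gather}
\ddot X=\de^{-2}b(t/\de)\,\xi(X)+F(t,X),\qquad X(0)=x,\quad\dot X(0)=v,\label{P1}\\
g(t,X,\dot X)=\theta(t,x,v)\,g_0(x,v),\qquad
\theta=\Theta\Big(\int_0^{t/\de}b(s)\chi(X(\de s))\dd s\Big),\label{P2}\\
F=\KK(\rho_g+mq_0)+\tilde E,\qquad m(t)=M-\iint g(t)\dd x\dd v.\label{P3}
\end{gather}
Thus the particles are absorbed according to the time they spend in $\supp\chi$, and the absorbed mass is stored in $\omega$ with the profile $q_0$.

\begin{theorem}\label{T.pulse}
For any $L>0$ there are $\de_0(L)>0$ and $C_0(L)>0$ with the following property. Suppose that $0<\de\le\de_0(L)$, the field $\xi$ is small, $\tilde E\in C(J_\de,C^2(\T^d))$, and
$$
\|g_0\|+|M|+\sup_t\|\tilde E(t)\|_{C^2}\le L .
$$
Then problem \eqref{P1}--\eqref{P3} has a solution with $F\in C(J_\de,C^1(\T^d))$ such that:
\begin{enumerate}
\item[(i)] $|F(t,x)|\le C_0(L)$ for all $t$ and $x$.
\item[(ii)] The functions $g$ and $m$ are of class $C^1$, and $\|g(t)\|\le C_1(\de)\|g_0\|$, where $C_1(\de)\ge1$ depends only on $\de$ and $\Theta$.
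\item[(iii)] The continuous function
$$
S=\p_tg+v\cdot\nabla_xg+\big(\de^{-2}b(t/\de)\xi+F\big)\cdot\nabla_vg
$$
vanishes for $x\notin\supp\chi$. Both $S$ and $\dot m$ vanish for $t$ close to $0$ or $\de$.
\end{enumerate}
\end{theorem}

The point of the theorem is that $C_0(L)$ does not depend on $\de$, although the pulse produces velocities of order $\de^{-1}$.

\begin{proof}
In this proof, the constants $C$ may depend on $\Theta$, but not on $\de$, $\xi$, $L$ or $C_0$. Let $C_0>0$ be a number to be chosen, assume that $\de^2C_0\le1/8$, and set
$$
\BB=\Big\{F\in C(J_\de,L^2(\T^d)):\ \sup_t|F(t)|_{3/2}\le C_0\Big\}.
$$
This set is complete for the metric of $C(J_\de,L^2)$. Since the embedding $C^{3/2}\subset C^1$ is compact, it is contained in $C(J_\de,C^1)$. For $F\in\BB$, we define $X$ and $g$ by \eqref{P1}, \eqref{P2}, define $m$ as in \eqref{P3}, and put $\TT F=\KK(\rho_g+mq_0)+\tilde E$. In the variable $s=t/\de\in[0,1]$, equation \eqref{P1} reads
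\begin{equation}\label{int}
X(s)=x+s\de v+\int_0^s(s-r)\,a(r,X(r))\dd r,
\end{equation}
where $a(s)=b(s)\xi+\de^2F(\de s)$ satisfies $|a(s)|_{3/2}\le1/4$.

\vspace{6pt}\textbf{Step 1.} We first check that (ii) and (iii) hold for every $F\in\BB$. The map $(x,v)\mapsto(X,\dot X)$ is a measure-preserving diffeomorphism of $\T^d\times\R^d$. This map and its inverse are of class $C^1$ in $(t,x,v)$, and their derivatives in $(x,v)$ are bounded by a constant depending only on $\de$. Hence $\theta$ is of class $C^1$, and its derivatives are bounded in terms of $\de$ and $\Theta$. Moreover, $|\dot X-v|\le(4\de)^{-1}$. This proves the assertions about $g$ in (ii). The remaining ones follow from the relations
$$
S(t,X,\dot X)=g_0\,\p_t\theta,\qquad m=M-\iint\theta g_0\dd x\dd v,
$$
because $\p_t\theta$ contains the factor $b(t/\de)\chi(X)$. We also see that $\rho_g$ is continuous in $(t,x)$, so that $\TT F\in C(J_\de,L^2)$.

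\vspace{6pt}\textbf{Step 2.} Let us estimate $\rho_g$ uniformly in $\de$. We fix $v$ and set $A=\p X/\p x$. By \eqref{int},
$$
A(s)=I+\int_0^s(s-r)\nabla a(r,X(r))A(r)\dd r .
$$
It follows that $\sup|A|\le1+\frac18\sup|A|$, and therefore
\begin{equation}\label{jac}
|A|\le8/7,\qquad|A-I|\le1/7 .
\end{equation}
Subtracting the equations for two points $x,x'$, we get
$$
\sup_s|A(s,x)-A(s,x')|\le\tfrac18\sup_s|A(s,x)-A(s,x')|+\tfrac18\big(\tfrac87\big)^{3/2}|x-x'|^{1/2},
$$
whence $|A(s,x)-A(s,x')|\le|x-x'|^{1/2}$.

By \eqref{jac}, for all $s$ and $v$ the map $x\mapsto X$ is a diffeomorphism of $\T^d$ with $\det A\ge(6/7)^d$. Its inverse $y\mapsto x(s,y,v)$ has Lipschitz constant at most $7/6$. In addition, $|\nabla_x\theta|\le C$. Since the phase flow preserves the measure, we have
\begin{equation}\label{weak}
\int\rho_g\,\varphi\dd y=\iint\theta\,g_0\,\varphi(X)\dd x\dd v,\qquad\varphi\in C(\T^d).
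\end{equation}
Changing the variable $x$ for each fixed $v$, we find
$$
\rho_g(\de s,y)=\int_{\R^d}\frac{\theta\,g_0}{\det A}\bigg|_{x=x(s,y,v)}\dd v .
$$
The norm of the integrand in $C^{1/2}(\T^d)$ does not exceed $CL(1+|v|)^{-\gamma}$. Consequently, $\|\rho_g(t)\|_{C^{1/2}}+|m(t)|\le CL$, and the Schauder estimate gives $|\TT F(t)|_{3/2}\le CL$. We take this last bound as $C_0(L)$. Then $\TT(\BB)\subset\BB$.

\vspace{6pt}\textbf{Step 3.} It remains to show that $\TT$ is a contraction for small $\de$. Let $F_1,F_2\in\BB$ be at distance $\kappa$ from each other, and let the indices $1,2$ mark the corresponding objects. We fix $v$ and write
$$
a_1(X_1)-a_2(X_2)=a_1(X_1)-a_1(X_2)+\de^2(F_1-F_2)(X_2).
$$
From \eqref{int} and the lower bound for the Jacobian of $X_2$, we obtain
$$
\sup_s\|X_1-X_2\|_{L^2_x}\le\tfrac18\sup_s\|X_1-X_2\|_{L^2_x}+C\de^2\kappa .
$$
Hence, uniformly in $s$ and $v$,
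$$
\|X_1-X_2\|_{L^2_x}+\|\theta_1-\theta_2\|_{L^2_x}\le C\de^2\kappa .
$$
The Jacobian matrices of the maps $X_2+\mu(X_1-X_2)$, $0\le\mu\le1$, also satisfy \eqref{jac}. So, for a smooth function $\varphi$,
\begin{align*}
\|\varphi(X_1)-\varphi(X_2)\|_{L^1_x}
&\le\|X_1-X_2\|_{L^2_x}\int_0^1\big\|(\nabla\varphi)\big(X_2+\mu(X_1-X_2)\big)\big\|_{L^2_x}\dd\mu\\
&\le C\de^2\kappa\,\|\varphi\|_{H^1}.
\end{align*}
We also have $\|\varphi(X_2)\|_{L^2_x}\le C\|\varphi\|_{L^2}$. Inserting these estimates in \eqref{weak} and integrating in $v$, we get
$$
\|\rho_{g_1}(t)-\rho_{g_2}(t)\|_{H^{-1}}+|m_1(t)-m_2(t)|\le CL\de^2\kappa .
$$
Thus $\sup_t\|\TT F_1-\TT F_2\|_{L^2}\le CL\de^2\kappa$. If $\de_0(L)$ is sufficiently small, then $\TT$ has a fixed point in $\BB$, and this is the required solution.
\end{proof}

\subsection{Continuity property of fast trajectories}\label{S2.3}

A subgroup $\La\subset\Z^d$ is \emph{primitive} if the relations $k\in\Z^d$ and $nk\in\La$, with an integer $n\ne0$, imply that $k\in\La$. Equivalently, $\La=\Z^d\cap V_\La$, where $V_\La$ is the real span of $\La$. In particular, a strict inclusion between primitive subgroups increases the rank.

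Let $\LL$ be the set of all primitive subgroups, including $\{0\}$ and $\Z^d$. It is countable. We view it as a subset of $\{0,1\}^{\Z^d}$ with the product topology. Each of the conditions defining a primitive subgroup involves finitely many coordinates, so $\LL$ is closed and hence compact.

For $\La\in\LL$, the image $H_\La$ of $V_\La^\perp$ in $\T^d$ is a subtorus. The quotient $\T_\La=\T^d/H_\La$ is a flat torus with tangent space $V_\La$, and we denote by $\pi_\La:\T^d\to\T_\La$ the projection. For a smooth function or vector field $\varphi=\sum\hat\varphi_ke_k$, we set
$$
\varphi^\La(x)=\int_{H_\La}\varphi(x+h)\dd h=\sum_{k\in\La}\hat\varphi_ke_k(x),
$$
where the integral is taken with respect to the Haar probability measure. This averaging does not increase the $C^m$ norms. By dominated convergence in the Fourier series, the map $\La\mapsto\varphi^\La$ is continuous from $\LL$ to $C^m(\T^d)$ for every $m$.

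The next result says that the oscillating part of a field has no effect on a fast trajectory. It plays the same role here as the continuity property in \cite[Theorem 2.3]{N11}.

\begin{theorem}\label{T.av}
Let $\La\in\LL$, let $\xi$ be a smooth vector field, and let $X_\nu\in C^2([0,1],\T^d)$ be such that, as $\nu\to\infty$,
$$
\sup_s|X_\nu''-b\,\xi(X_\nu)|\to0,\qquad\pi_\La X_\nu(0)\to\pi_\La x
$$
for some $x\in\T^d$. Assume that the velocities $w_\nu=X_\nu'(0)$ satisfy
\begin{equation}\label{gap}
k\cdot w_\nu\to0\ \text{ for }k\in\La,\qquad|k\cdot w_\nu|\to\infty\ \text{ for }k\in\Z^d\setminus\La .
\end{equation}
Let $y$ be the solution of the problem $y''=b\,\xi^\La(y)$, $y(0)=x$, $y'(0)=0$. Then
$$
\pi_\La X_\nu(1)\to\pi_\La y(1),\qquad
\int_0^1b\,\chi(X_\nu)\dd s\to\int_0^1b\,\chi^\La(y)\dd s .
$$
\end{theorem}

\begin{proof}
Choose $h_\nu\in H_\La$ with $X_\nu(0)-h_\nu\to x$, and put $Y_\nu(s)=X_\nu(s)-h_\nu-sw_\nu$. Then $Y_\nu(0)\to x$ and $Y_\nu'(0)=0$. The functions $Y_\nu''$, and therefore $Y_\nu'$, are uniformly bounded. We claim that, for every smooth $\varphi$,
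\begin{equation}\label{relax}
\sup_{s\in[0,1]}\Big|\int_0^sb\,\big(\varphi(X_\nu)-\varphi^\La(Y_\nu)\big)\dd r\Big|\to0 .
\end{equation}
As $\sum|\hat\varphi_k|<\infty$, it is enough to consider $\varphi=e_k$. We have
$$
e_k(X_\nu(r))=e_k(h_\nu)\,e^{2\pi ir\,k\cdot w_\nu}\,e_k(Y_\nu(r)).
$$
If $k\in\La$, then $e_k^\La=e_k$, $e_k(h_\nu)=1$ and $k\cdot w_\nu\to0$, so the integrand in \eqref{relax} tends to zero uniformly. If $k\notin\La$, then $e_k^\La=0$, and an integration by parts bounds the integral by $C_k|k\cdot w_\nu|^{-1}$, with $C_k$ independent of $\nu$ and $s$. This proves \eqref{relax}.

Taking $\varphi=\xi$, we see that
$$
Y_\nu'(s)=\int_0^sb\,\xi^\La(Y_\nu)\dd r+o(1)
$$
uniformly in $s$. By the Gronwall inequality, $Y_\nu\to y$ uniformly. The orthogonal projection of $w_\nu$ to $V_\La$ tends to zero, which gives the first limit. The second one follows from \eqref{relax} with $\varphi=\chi$.
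\end{proof}

\section{Main results}

\subsection{Controllability of the Vlasov--Poisson system}\label{S3.1}

Let $\DD$ be the Fr\'echet space of smooth real functions on $\T^d$ that have zero mean and are supported in $\overline B$. Together with Lemma \ref{L.uniq}, the theorem below implies the Main theorem.

\begin{theorem}\label{T.main}
There are $q_1,q_2\in\DD$ such that for any $T,L>0$ one can find $u_1,u_2\in C_0^\infty(0,T)$ with the following property. Let $f_0,f_1\in\XX$ satisfy \eqref{mass}, let $\tilde E\in C(J_T,C^2(\T^d))$, and let
$$
\|f_0\|+\|f_1\|+\sup_t\|\tilde E(t)\|_{C^2}\le L .
$$
Then there is a continuous function $G$ supported in $J_T\times\omega\times\R^d$ for which problem \eqref{VP1}--\eqref{VP3} has a regular solution $f$ on $J_T$ with constant total mass and $f(T)=f_1$. If $f_0,f_1\ge0$, then
$$
h:=f-\big(u_1(t)q_1(x)+u_2(t)q_2(x)\big)Z(v)\ge0 .
$$
\end{theorem}

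One may think of $q_1,q_2$ as two electrodes placed in $\omega$, and of $h$ as the distribution of the particles. It is non-negative, has constant mass, and solves the Vlasov equation with the field $\KK(\rho_h+u_1q_1+u_2q_2)+\tilde E$ and with a source supported in $\omega$. The signals $u_1,u_2$ are the same for all data in a given ball.

When the mass is conserved and the time is arbitrary, one cannot ask that $f$ itself be non-negative in $\omega$.

\begin{proposition}
Let $f_0,f_1\in\XX$ differ at some point $(x,v)$ with $x\notin\overline\omega$, and let $\tilde E=0$. There is $T_*>0$ such that, for $T<T_*$, no non-negative regular solution with constant mass and with a control supported in $J_T\times\omega\times\R^d$ joins $f_0$ to $f_1$ in time $T$.
\end{proposition}

\begin{proof}
Choose $\varphi\in C_0^\infty((\T^d\setminus\overline\omega)\times\R^d)$ with $\iint\varphi\,(\arctan f_1-\arctan f_0)\dd x\dd v=1$. Let $f$ be a solution with the stated properties, and let $M$ be the mass of $f_0$. Then $\|E(t)\|_{L^1}\le CM$. Since $G=0$ on the support of $\varphi$, we get
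$$
1=\int_0^T\!\!\iint(v\cdot\nabla_x\varphi+E\cdot\nabla_v\varphi)\arctan f\dd x\dd v\dd t\le C_\varphi(1+M)\,T .
$$
This is the required lower bound for $T$.
\end{proof}

\subsection{Proof of Theorem \ref{T.main}}

We need a sequence of pulses that brings every particle to $\omega$, whatever its initial position and velocity, and that tolerates an additional force.

\begin{definition}\label{D.cap}
Let $c>0$ and $R\ge2$. A sequence of small fields $\xi_1,\dots,\xi_N$ is $(c,R)$-capturing if the following holds. Let $\de_1,\dots,\de_N$ be positive numbers with $\de_{j+1}\le\de_j/R$, and let $t_0=0$, $t_j=\de_1+\dots+\de_j$. Let $X\in C^2([0,t_N],\T^d)$ be a curve whose pieces $X_j(s)=X(t_{j-1}+\de_js)$ satisfy
\begin{equation}\label{cap1}
|X_j''(s)-b(s)\xi_j(X_j(s))|\le1/R,\qquad s\in[0,1],\quad j=1,\dots,N .
\end{equation}
Then, for at least one index $j$,
\begin{equation}\label{cap2}
\int_0^1b(s)\chi(X_j(s))\dd s\ge c .
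\end{equation}
\end{definition}

\begin{theorem}\label{T.cap}
There are $q_1,q_2\in\DD$, constants $c>0$, $R\ge2$, and functions $\eta_1,\dots,\eta_N\in\lspan\{q_1,q_2\}$ such that the sequence $\xi_j=\KK\eta_j$ is $(c,R)$-capturing.
\end{theorem}

We postpone the proof to Section \ref{S4} and derive Theorem \ref{T.main}. Let $M$ be the common value of the integrals in \eqref{mass}. We shall steer $f_0$ to the state $Mq_0Z$ and then use reversibility. From now on, the function $\Theta$ in Theorem \ref{T.pulse} is chosen to vanish on $[c,\infty)$.

\vspace{6pt}\textbf{Step 1.} We choose the durations of the pulses. Since $|M|\le C\|f_0\|$, there is $L_1$, depending only on $L$, such that
$$
\|f_i\|+|M|+\sup_t\|\tilde E(t)\|_{C^2}\le L_1,\qquad i=0,1 .
$$
For $j=1,\dots,N$ in turn, we take $\de_j>0$ so small that
\begin{equation}\label{dur}
\de_j\le\de_0(L_j),\qquad\de_j^2\,C_0(L_j)\le\frac1R,\qquad\de_j\le\frac{T}{4N},\qquad\de_j\le\frac{\de_{j-1}}R,
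\end{equation}
the last condition being omitted for $j=1$, and we set $L_{j+1}=C_1(\de_j)L_j$. Define $t_j$ as in Definition \ref{D.cap}, so that $t_N\le T/4$, and put
$$
\eta(t,x)=\sum_{j=1}^N\de_j^{-2}\,b\Big(\frac{t-t_{j-1}}{\de_j}\Big)\eta_j(x).
$$
This function is smooth, takes values in $\lspan\{q_1,q_2\}$, and depends only on $T$ and $L$.

\vspace{6pt}\textbf{Step 2.} Starting from $g(0)=f_0$, we apply Theorem \ref{T.pulse} successively on the intervals $[t_{j-1},t_j]$, with the field $\xi_j$ and the initial state $g(t_{j-1})$. By assertion (ii) and the choice of $L_j$, its hypothesis holds on the $j$th interval with the constant $L_j$. We obtain functions $g,m,F,S$ on $[0,t_N]$ such that
\begin{equation}\label{geq}
\p_tg+v\cdot\nabla_xg+E\cdot\nabla_vg=S,\qquad E=\KK(\rho_g+mq_0+\eta)+\tilde E .
\end{equation}
The functions $g$, $\nabla_{x,v}g$, $m$ and $E$ are continuous across the times $t_j$, and $S$, $\dot m$ vanish near these times. In view of \eqref{geq}, both $g$ and $m$ are of class $C^1$ on the whole interval.

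Let $X$ be the solution of $\ddot X=E(t,X)$ issued from an arbitrary point $(x,v)$. Its pieces satisfy
$$
|X_j''-b\,\xi_j(X_j)|\le\de_j^2\,C_0(L_j)\le1/R
$$
by assertion (i) of Theorem \ref{T.pulse} and by \eqref{dur}. Hence \eqref{cap2} holds for some $j$, and \eqref{P2} gives
$$
g(t_N,X(t_N),\dot X(t_N))=f_0(x,v)\prod_{j=1}^N\Theta\Big(\int_0^1b\,\chi(X_j)\dd s\Big)=0 .
$$
The phase flow is onto, so $g(t_N)=0$. Since $S=0$ for $t$ near $t_N$, we have $g=0$ and $m=M$ for such $t$. We extend our functions to $[0,T/2]$ by setting $g=S=0$ and $m=M$ for $t\ge t_N$, with $E$ still given by \eqref{geq}.

\vspace{6pt}\textbf{Step 3.} For $t\in[0,T/2]$, define
\begin{align*}
f&=g+(mq_0+\eta)Z,\\
G&=S+(\p_t+v\cdot\nabla_x+E\cdot\nabla_v)\big[(mq_0+\eta)Z\big].
\end{align*}
Then $\rho_f=\rho_g+mq_0+\eta$, so that $f$ is a regular solution of \eqref{VP1}, \eqref{VP2}. The function $G$ is continuous and vanishes when $x$ is outside a compact subset of $\omega$. Since $m(0)=0$, we have $f(0)=f_0$. Since $\eta$ has zero mean, the mass of $f(t)$ equals $M$. Moreover,
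$$
f(t)=Mq_0Z\qquad\text{for }T/4\le t\le T/2 .
$$
If $f_0\ge0$, then the inequality $0\le\theta\le1$ shows that $g\ge0$ and $\iint g(t)\dd x\dd v\le M$. In this case $m\ge0$ and $f-\eta Z\ge0$.

We repeat the construction, with the same $\eta$, for the initial state $f_1(x,-v)$ and the external field $\tilde E(T-t,x)$. Reversing the resulting solution as in \eqref{rev}, we obtain a solution on $[T/2,T]$ that ends at $f_1$. It equals $Mq_0Z$ on $[T/2,3T/4]$, because $Z$ is even. The two solutions together form the required trajectory, and $u_1,u_2$ are given by $u_1(t)q_1+u_2(t)q_2=\eta(t)+\eta(T-t)$. \qed

\section{Proof of Theorem \ref{T.cap}}\label{S4}

\subsection{Reduction to the extended systems}

The following proposition, proved in Subsection \ref{S4.2}, states that one control serves for all the averaged versions of \eqref{ext}.

\begin{proposition}\label{P.ext}
There are $q_1,q_2\in\DD$, a constant $c>0$, and a piecewise constant function $\xi:[0,1]\to\lspan\{\KK q_1,\KK q_2\}$ such that, for any $\La\in\LL$ and $x\in\T^d$, the solution of the problem
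\begin{equation}\label{extL}
\dot z=\xi^\La(t,z),\qquad z(0)=x
\end{equation}
satisfies $\max_{t\in[0,1]}\chi^\La(z(t))\ge3c$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T.cap}]
\textbf{Step 1.} We replace the control $\xi$ of Proposition \ref{P.ext} by pulses. For an integer $n\ge1$, set
$$
\xi_j=\int_{(j-1)/n}^{j/n}\xi(t)\dd t,\qquad j=1,\dots,n .
$$
These fields belong to $\lspan\{\KK q_1,\KK q_2\}$, and $\|\xi_j\|_{C^2}=O(n^{-1})$. Given $\La\in\LL$ and $x\in\T^d$, define curves $y_1,\dots,y_n$ on $[0,1]$ by
\begin{equation}\label{ycurves}
y_j''=b\,\xi_j^\La(y_j),\qquad y_j'(0)=0,\qquad y_1(0)=x,\quad y_{j+1}(0)=y_j(1).
\end{equation}
All the error terms below are uniform in $\La$, $x$ and $j$. From the relation
$$
y_j(s)=y_j(0)+\int_0^s(s-r)b(r)\xi_j^\La(y_j(r))\dd r
$$
and the normalization of $b$, we get $y_j(s)=y_j(0)+O(n^{-1})$ and
$$
y_j(1)=y_j(0)+\xi_j^\La(y_j(0))+O(n^{-2}).
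$$
The values $z_j=z(j/n)$ of the solution of \eqref{extL} satisfy the same recursion:
$$
z_j=z_{j-1}+\xi_j^\La(z_{j-1})+O(n^{-2}).
$$
The Lipschitz constant of $\xi_j^\La$ is $O(n^{-1})$, so the discrete Gronwall inequality yields
$$
y_j(s)-z(t)=O(n^{-1})\qquad\text{for }s\in[0,1],\quad\frac{j-1}n\le t\le\frac jn .
$$
The functions $\chi^\La$ are uniformly Lipschitz, and $\int_0^1b\dd s\ge1$. We can therefore fix $n$ so large that the fields $\xi_j$ are small and
\begin{equation}\label{hit}
\max_{1\le j\le n}\int_0^1b\,\chi^\La(y_j)\dd s\ge2c\qquad\text{for all }\La\in\LL,\ x\in\T^d .
\end{equation}
Let $N=(d+1)n$, and extend the sequence $\xi_j$ to $1\le j\le N$ by the rule $\xi_{j+n}=\xi_j$. We shall prove that it is $(c,R)$-capturing for some $R$.

\vspace{6pt}\textbf{Step 2.} Assume the contrary. Then, for every integer $\nu\ge2$, there are durations $\de_j^\nu$ with $\de^\nu_{j+1}\le\de^\nu_j/\nu$ and a curve $X^\nu$ that satisfies \eqref{cap1} with $R=\nu$, while
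\begin{equation}\label{miss}
\int_0^1b\,\chi(X_j^\nu)\dd s<c,\qquad j=1,\dots,N .
\end{equation}
Let $v^\nu=\dot X^\nu(0)$ and $w_j^\nu=(X_j^\nu)'(0)$. Since $|(X_i^\nu)''|\le1$, the velocity $\dot X^\nu$ changes by at most $1/\de_i^\nu$ during the $i$th pulse. Hence
\begin{equation}\label{forget}
|w_j^\nu-\de_j^\nu v^\nu|\le\sum_{i<j}\frac{\de_j^\nu}{\de_i^\nu}\le\frac N\nu\to0 .
\end{equation}
By a diagonal argument, we may pass to a subsequence along which the limits
$$
\ell_j(k)=\lim_{\nu\to\infty}\de_j^\nu\,|k\cdot v^\nu|\in[0,\infty]
$$
exist for all $k\in\Z^d$ and $j=1,\dots,N$. They satisfy $\ell_j(k+k')\le\ell_j(k)+\ell_j(k')$ and $\ell_j(pk)=|p|\,\ell_j(k)$ for integers $p\ne0$. Thus the sets
$$
\La_j^0=\{k:\ell_j(k)=0\},\qquad\La_j=\{k:\ell_j(k)<\infty\}
$$
belong to $\LL$. Since $\de_{j+1}^\nu/\de_j^\nu\to0$, they form a chain:
$$
\La_1^0\subset\La_1\subset\La_2^0\subset\La_2\subset\dots\subset\La_N^0\subset\La_N .
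$$
A strict inclusion increases the rank, so at most $d$ of these inclusions are strict. Consequently, among the $d+1$ blocks of indices $\{pn+1,\dots,pn+n\}$, $0\le p\le d$, there is one on which all the groups $\La_j^0$ and $\La_j$ are equal to the same $\La\in\LL$. By \eqref{forget}, condition \eqref{gap} holds with this $\La$ for the velocities $w_j^\nu$, for every $j$ in the block.

\vspace{6pt}\textbf{Step 3.} Passing to a further subsequence, we may assume that $X^\nu_{pn+1}(0)$ converges to a point $x\in\T^d$. Let $y_1,\dots,y_n$ be the curves \eqref{ycurves} corresponding to $\La$ and $x$. We apply Theorem \ref{T.av} to $X^\nu_{pn+j}$ for $j=1,\dots,n$ in turn. Its first conclusion for one index gives the convergence of initial points required for the next. We obtain
$$
\int_0^1b\,\chi(X^\nu_{pn+j})\dd s\to\int_0^1b\,\chi^\La(y_j)\dd s,\qquad j=1,\dots,n .
$$
By \eqref{hit}, one of these limits is at least $2c$. This contradicts \eqref{miss}.
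\end{proof}

\subsection{Proof of Proposition \ref{P.ext}}\label{S4.2}

We first state a version of the proposition in which the control may depend on $\La$ and $x$.

\begin{lemma}\label{L.two}
There are $q_1,q_2\in\DD$ with the following property. For any $\La\in\LL$ and $x\in\T^d$, there is a piecewise constant function $\xi:[0,1]\to\lspan\{\KK q_1,\KK q_2\}$ such that the solution of \eqref{extL} satisfies $\chi^\La(z(1))>0$.
\end{lemma}

The proposition follows from this lemma by compactness. For a fixed control, $\chi^\La(z(t))$ is a continuous function of $(t,\La,x)$; see Subsection \ref{S2.3}. Hence a control that is suitable for a pair $(\La,x)$ is suitable for all nearby pairs. As $\LL\times\T^d$ is compact, there are finitely many controls $\zeta_1,\dots,\zeta_l$ such that each pair is served by at least one of them.

Extend $\zeta_i$ to $[0,2]$ by setting $\zeta_i(t)=-\zeta_i(2-t)$ for $t>1$. For every $\La$, each trajectory of $\zeta_i^\La$ retraces its path and is back at its starting point at time~$2$. We concatenate these $l$ controls and rescale the time interval to $[0,1]$, multiplying the control by $2l$. For the resulting function $\xi$, the quantity $\max_t\chi^\La(z(t))$ is positive for every $(\La,x)$. Being continuous on a compact space, it has a positive minimum, which we denote by $3c$. \qed

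\begin{proof}[Proof of Lemma \ref{L.two}]
For $q\in\DD$, we write $\xi_q^\La=(\KK q)^\La$. This field is the gradient of an $H_\La$-invariant function. It takes values in $V_\La$ and can be regarded as a gradient field on $\T_\La$. The function $\chi^\La$ is also defined on $\T_\La$, so it suffices to work on this torus. Set
$$
D_\La=\{x\in\T_\La:\chi^\La(x)=0\}.
$$
This compact set does not meet $\pi_\La(\overline B)$, because $\chi\ge0$ and $\chi=1$ on $\overline B$. It follows that
\begin{equation}\label{divfree}
\nabla\cdot\xi_q^\La=\sigma q^\La=0\quad\text{on }D_\La .
\end{equation}
We have to move every point out of $D_\La$. Only those $\La$ for which $D_\La\ne\varnothing$ need to be considered. Their rank $r$ is at least $1$.

\vspace{6pt}\textbf{Step 1.} Let us show that
\begin{equation}\label{span}
\{\xi_q^\La(x):q\in\DD\}=V_\La\qquad\text{for }x\in\T^d\setminus(\overline B+H_\La).
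\end{equation}
We have $\xi_q^\La=\sigma\nabla\Gamma*q$, where
$$
\Gamma=-\sum_{k\in\La\setminus\{0\}}\frac{e_k}{4\pi^2|k|^2}.
$$
Up to a constant factor, $\Gamma$ is the Green function of the flat torus $\T_\La$, lifted to $\T^d$. So it is real-analytic outside $H_\La$, and its gradient in the sense of distributions is an integrable function.

Suppose that a vector $w\in V_\La$ is orthogonal to the subspace on the left-hand side of \eqref{span}. Then the function $\psi(y)=w\cdot\nabla\Gamma(x-y)$ is orthogonal to $\DD$, and hence is constant on $B$. It is analytic on the set $\T^d\setminus(x+H_\La)$, which contains $B$. This set is connected, since it is fibred, with connected fibres, over a torus with one point removed. Therefore $\psi$ is constant almost everywhere. Computing its Fourier coefficients, we get $w\cdot k=0$ for all $k\in\La$. Thus $w=0$, and \eqref{span} is proved.

\vspace{6pt}\textbf{Step 2.} We now choose $q_1$. Let $\OO_\La$ be the set of $q\in\DD$ such that all the zeros of $\xi_q^\La$ in $D_\La$ are non-degenerate. It is open, because $D_\La$ is compact. To see that it is dense, we use \eqref{span} and compactness to find $p_1,\dots,p_l\in\DD$ such that the fields $\xi_{p_i}^\La$ span $V_\La$ at each point of an open set $U\supset D_\La$. For any $q\in\DD$, the map
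$$
\R^l\times U\to V_\La,\qquad(\alpha,x)\mapsto\xi_q^\La(x)+\sum_i\alpha_i\xi_{p_i}^\La(x)
$$
is a submersion. By the parametric form of Sard's theorem, $q+\sum\alpha_ip_i\in\OO_\La$ for almost every $\alpha$.

Since $\LL$ is countable, Baire's theorem provides a function $q_1$ that belongs to all the sets $\OO_\La$. For each $\La$, the set $\Sigma_\La$ of zeros of $\xi_{q_1}^\La$ in $D_\La$ is finite.

Let $W_\La\subset\T_\La$ be the set of points whose forward trajectory under $\xi_{q_1}^\La$ is not contained in $D_\La$. This set is open. If $x\notin W_\La$, then the limit set of its trajectory is a connected subset of $D_\La$. It consists of zeros of the field, since the field is a gradient. Hence
\begin{equation}\label{conv}
\text{the trajectory of any $x\notin W_\La$ converges to a point of $\Sigma_\La$.}
\end{equation}
At a point of $\Sigma_\La$, the Jacobian matrix of $\xi_{q_1}^\La$ is symmetric and invertible, and its trace is zero by \eqref{divfree}. (In particular, $\Sigma_\La$ is empty if $r=1$.) Such a point is a hyperbolic equilibrium with at least one positive eigenvalue. Its stable manifold has dimension less than $r$, and so has measure zero. We conclude from \eqref{conv} that $W_\La$ is dense in $\T_\La$.

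\vspace{6pt}\textbf{Step 3.} We next choose $q_2$. For $x_*\in\Sigma_\La$, let $\OO_{\La,x_*}$ be the set of $q\in\DD$ such that the forward trajectory of $x_*$ under $\xi_q^\La$ meets $W_\La$. This set is open. Let us check that it is dense.

Fix $q\in\DD$. By \eqref{span}, there are $p_1,\dots,p_r\in\DD$ for which the vectors $\xi_{p_i}^\La(x_*)$ form a basis of $V_\La$. Let $z(t,\alpha)$ be the trajectory of $x_*$ under the field corresponding to $q+\sum\alpha_ip_i$. The variational equation gives
$$
\p_{\alpha_i}z(t,0)=t\,\xi_{p_i}^\La(x_*)+O(t^2).
$$
Hence, for a small fixed $t>0$, the map $\alpha\mapsto z(t,\alpha)$ is a local diffeomorphism at $\alpha=0$. As $W_\La$ is dense, there are arbitrarily small $\alpha$ with $z(t,\alpha)\in W_\La$. This proves the density of $\OO_{\La,x_*}$. There are countably many pairs $(\La,x_*)$, so Baire's theorem provides a function $q_2$ that belongs to all these sets.

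\vspace{6pt}\textbf{Step 4.} Let $x\in\T_\La$. If $x\in W_\La$, then the flow of $\xi_{q_1}^\La$ takes $x$ out of $D_\La$. Otherwise, by \eqref{conv}, this flow brings $x$ arbitrarily close to a point $x_*\in\Sigma_\La$. By Step 3, at a suitable time the flow of $\xi_{q_2}^\La$ maps $x_*$, and hence a neighbourhood of $x_*$, into the open set $W_\La$. From there, the flow of $\xi_{q_1}^\La$ leads out of $D_\La$.

In both cases, a point where $\chi^\La>0$ is reached along at most three arcs. Rescaling time, we obtain the required control on $[0,1]$.
\end{proof}

\end{document}
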